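\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title{A density theorem for exceptional eigenvalues of moduli spaces of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yoccoz conjectured that Selberg's bound $\frac14$ holds for the foliated Laplacian on the congruence covers of every stratum of abelian differentials. We prove that it holds in the sense of density. In genus $g\geq 2$, the number of eigenvalues below $\frac14-\epsilon$ at level $q$ is at most a constant times $q^{-2(g-1)}$ times the degree of the cover. The exponent does not depend on $\epsilon$, and near $\frac14$ our bound is stronger than the Sarnak--Xue density hypothesis. The main step is a form of the Avila--Gou\"ezel finiteness theorem that is uniform over all covers. For quadratic differentials, in contrast, the number of such eigenvalues can be proportional to the degree.
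\end{abstract}

\section{Introduction}

Write $\Lambda(q)$ for the kernel of $\SL_2(\Z)\to\SL_2(\Z/q\Z)$, and put $X(q)=\Lambda(q)\backslash\mathbb{H}$. An eigenvalue of the Laplacian on $X(q)$ is called \emph{exceptional} if it lies in $(0,\frac14)$. Selberg \cite{S} conjectured that there are none, and proved that there are none below $\frac3{16}$. The best bound known is $\frac{975}{4096}$, due to Kim and Sarnak \cite{Kim}. For many purposes it is enough to know that exceptional eigenvalues are rare.

\begin{thm}[Huxley \cite{Hu}]\label{thm:huxley}
For $0<u<1$ and $\epsilon>0$, the number of eigenvalues of $X(q)$ in $[0,\frac{1-u^2}4]$ is $O_\epsilon(|\SL_2(\Z/q\Z)|^{1-u+\epsilon})$.
\end{thm}

Sarnak and Xue \cite{SX} proposed bounds of this shape, which interpolate between the trivial representation and the tempered spectrum, as a general substitute for the Ramanujan and Selberg conjectures. This is their \emph{density hypothesis}.

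We study the same question in higher genus. Let $\M$ be a connected component of a stratum of unit area abelian differentials of genus $g\geq2$, with its Masur--Veech measure. The action of the mapping class group on homology modulo $q$ defines a cover $\M(q)\to\M$ with deck group
\[
\Gamma_q=\Sp_{2g}(\Z/q\Z).
\]
The group $\SL_2(\R)$ acts on $\M(q)$. Its Casimir operator on rotation invariant functions is the \emph{foliated Laplacian} $\Delta_{\M(q)}$, whose spectrum in $(0,\frac14)$ records the complementary series in $L^2(\M(q))$. The following conjecture is stated in \cite{M}; see also \cite{AG}.

\begin{conjecture}[Yoccoz]\label{conj}
For all $\M$ and $q$, the operator $\Delta_{\M(q)}$ has no spectrum in $(0,\frac14)$.
\end{conjecture}

Avila, Gou\"ezel and Yoccoz \cite{AGY} proved that $\Delta_\M$ has a spectral gap. Avila and Gou\"ezel \cite{AG} proved that, on any fixed finite cover, the spectrum in $[0,\frac14-\epsilon]$ consists of finitely many eigenvalues of finite multiplicity. So for $0<u<1$ we may define
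\[
N(q,u)=\#\Big\{\text{eigenvalues of $\Delta_{\M(q)}$ in $\big[0,\tfrac{1-u^2}4\big]$, with multiplicity}\Big\}.
\]
Magee \cite{M}, using \cite{AMY,GR}, obtained a gap that is uniform over all $q$ coprime to a fixed integer. His gap is not explicit, and between it and $\frac14$ these results do not bound $N(q,u)$ in terms of $q$. The usual trace arguments do not apply, because $\Delta_{\M(q)}$ is not elliptic and its heat operator is not even locally of trace class.

Our main theorem is a density theorem that reaches all the way to $\frac14$.

\begin{thm}\label{thm:main}
For every $\M$ and every $u\in(0,1)$ there is $C>0$ such that for all $q\geq2$,
\[
N(q,u)\leq C\,|\Gamma_q|\,q^{-2(g-1+u)}.
\]
\end{thm}

In Theorem \ref{thm:huxley} the saving over the degree disappears as $u\to0$. In Theorem \ref{thm:main} it is always at least $q^{2(g-1)}$. Since $|\Gamma_q|\asymp q^{g(2g+1)}$, our bound is stronger than the Sarnak--Xue bound $|\Gamma_q|^{1-u}$ when $u<\frac{2g-2}{2g^2+g-2}$. It is weaker for larger $u$.

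The proof treats one representation at a time. For a unitary representation $\rho$ of the mapping class group, let $\E(\rho,u)$ be the spectral subspace for $[0,\frac{1-u^2}4]$ of the foliated Laplacian on sections of the associated flat bundle. Put $N(\rho,u)=\dim\E(\rho,u)$. If $\rho$ is a finite dimensional representation of $\Gamma_q$, set
\[
\theta(\rho)=q^{-2g}+\max_{\sigma\in\Gamma_q\setminus\{\pm1\}}\frac{|\tr\rho(\sigma)|}{\dim\rho}.
\]

\begin{thm}\label{thm:twisted}
For every $\M$ and $u\in(0,1)$ there is $C>0$ such that for all $q\geq 2$ and all finite dimensional unitary representations $\rho$ of $\Gamma_q$,
\[
N(\rho,u)\leq C\,\dim\rho\cdot\theta(\rho)^{(g-1+u)/g}.
\]
\end{thm}

Theorem \ref{thm:main} is the case of the regular representation, where $\theta=q^{-2g}$. If $q$ is prime and $\rho$ is irreducible and nontrivial, Gluck's character bound \cite{Gl} gives $\theta(\rho)\ll q^{-1/2}$. So there is also a power saving for the new eigenvalues of every intermediate cover of prime level.

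The main ingredient replaces ellipticity. It holds on any affine invariant submanifold $\N$ of a stratum. We write $\tN$ for the lift of $\N$ to Teichm\"uller space and $\nu$ for its invariant measure.

\begin{thm}\label{thm:uniform}
For every $\N$ and $u\in(0,1)$ there are real functions $\phi_1,\dots,\phi_m\in C_c^\infty(\tN)$ with the following property. For every unitary representation $(\rho,V)$ of the mapping class group, of finite or infinite dimension, and every $f\in\E(\rho,u)$,
\[
\|f\|^2\leq\sum_{j=1}^m\Big|\int_{\tN}\phi_jf\,d\nu\Big|_V^2 .
\]
In particular $N(\rho,u)\leq m\dim\rho$.
\end{thm}

For trivial $\rho$ this recovers the finiteness theorem of \cite{AG}, by a different and much shorter argument. What is new, and what we need, is that the $\phi_j$ do not depend on $\rho$.

Theorem \ref{thm:main} is not a formal consequence of the growth of the covers. Let $\Q$ be the space of unit area quadratic differentials on tori with $n\geq2$ punctures, with at most simple poles at the punctures, and give it the Masur--Veech measure. Let $\Q(q)$ be the cover defined by the homology of the closed torus modulo $q$.

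\begin{prop}\label{prop:quad}
There are $\lambda<\frac14$ and $c>0$ such that for all large $q$, the foliated Laplacian of $\Q(q)$ has at least $c\,|\SL_2(\Z/q\Z)|$ eigenvalues in $(0,\lambda]$.
\end{prop}

We do not decide Conjecture \ref{conj} itself, and we do not obtain a numerical spectral gap. The constant $C$ in Theorem \ref{thm:main} comes from a compactness argument and is not effective.

\subsection{The ideas of the proof}

There are three steps.

\emph{Oscillation is tempered.} If Theorem \ref{thm:uniform} failed, there would be unit vectors in the spaces $\E(\rho,u)$ that oscillate more and more rapidly or escape into the cusps. The cusps are handled by the recurrence estimate of Eskin and Masur, as in \cite{AG}. Oscillation is recorded by a defect measure on the cosphere bundle, in the sense of G\'erard \cite{Ge} and Tartar \cite{T}.

The key observation is that every nonzero covector determines a probability measure on $\mathbf{P}^1(\R)$, equivariantly for $\SL_2(\R)$. In the hardest case the covector defines a self-map of the hyperbolic plane through the Hodge norm. Forni's inequality says that this map shortens distances, and we take its Denjoy--Wolff point. It follows that oscillating sequences decorrelate at least as fast as the Harish-Chandra function, which exceptional vectors cannot do.

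The principle that amenable actions give tempered representations is classical \cite{Ku}. Symbolic calculus was used to bound essential norms of random averaging operators by DeWitt and Dolgopyat \cite{DD}.

\emph{Returns are spread out modulo $q$.} An orbit segment of length $t$ that returns to a fixed compact set has a monodromy. Up to bounded ambiguity, the monodromy is determined by where it sends one integral cohomology class. Counting lattice points then shows that each residue class modulo $q$ has probability $O((e^{-t}+q^{-1})^{2g})$. This is in the spirit of the counting in \cite{EMR}.

\emph{Compress before taking a trace.} The method of \cite{SX} uses a positive definite kernel, so the tempered spectrum contributes to the trace. This is why the saving vanishes at $\frac14$. We instead compress the averaging operator to the span of the translates of the $\phi_j$, and estimate the Hilbert--Schmidt norm of the resulting finite matrix. Theorem \ref{thm:uniform} shows that the compression loses no exceptional eigenvalue. Its entries decay like $e^{-2gt}$ until they reach $q^{-2g}$, far faster than the tempered rate $e^{-t}$. Hilbert--Schmidt norms of transfer operators are used in a related way by Magee and Naud \cite{MN}.

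\section{Background}

Throughout, $G=\SL_2(\R)$, $K=\mathrm{SO}(2)$ and $a_t=\mathrm{diag}(e^t,e^{-t})$.

\subsection{Strata and affine invariant submanifolds}

Fix a closed surface $S$ of genus $g$, a finite set $\Sigma\subset S$, and the orders of the zeros at the points of $\Sigma$. Let $\Gamma$ be the mapping class group of $S$ fixing $\Sigma$ pointwise, and let $\Pi_q:\Gamma\to\Gamma_q$ be its action on homology modulo $q$. The Teichm\"uller space of abelian differentials of this type has local \emph{period coordinates}
\[
X\mapsto(x,y)\in H^1(S,\Sigma;\R)\otimes\R^2 .
\]
The group $G$ acts on the factor $\R^2$. The group $\Gamma$ acts properly discontinuously and commutes with $G$. Let $p:H^1(S,\Sigma;\R)\to H^1(S;\R)$ be the natural map. Then $\Gamma$ acts trivially on $\ker p$.

Let $\N$ be the unit area part of an affine invariant submanifold \cite{EMi}. Let $\tN$ be its preimage in Teichm\"uller space, with branches separated at self-crossings. This is a manifold, possibly disconnected, on which $G\times\Gamma$ acts preserving a smooth measure $\nu$. The tangent space at $X$ to the cone over $\tN$ is $T_X\otimes\R^2$, where $T_X\subset H^1(S,\Sigma;\R)$ is locally constant and contains the plane $P_X=\mathrm{span}(x,y)$.

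When $\N=\M$ we write $\tM$, and $T_X$ is the whole space, of dimension $d=2g+|\Sigma|-1$. By definition $\M(q)=\ker\Pi_q\backslash\tM$.

\subsection{Sections of flat bundles}

Choose a smooth function $\omega\geq0$ on $\tN$ such that $w=\omega^2$ satisfies $\sum_{\gamma\in\Gamma}w(\gamma X)=1$, and such that the support of $\omega$ meets the $\Gamma$-orbit of each compact set in a compact set. For a $\Gamma$-invariant function $F\geq0$ put $\int_\N F=\int wF\,d\nu$. This does not depend on the choice of $w$, so it is $G$-invariant.

For a unitary representation $(\rho,V)$ of $\Gamma$, let $L^2(\rho)$ be the space of measurable $f:\tN\to V$ with
\[
f(\gamma X)=\rho(\gamma)f(X),\qquad\|f\|^2=\int_\N|f|_V^2<\infty .
\]
The group $G$ acts unitarily by $\pi(h)f=f\circ h^{-1}$. If $\N=\M$ and $\rho$ is the regular representation of $\Gamma_q$, then $L^2(\rho)\cong L^2(\M(q))$.

For a real function $\phi\in C_c(\tN)$ define $I_\phi f=\int\phi f\,d\nu\in V$. If $\Omega\subset\tN$ is compact, then
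\begin{equation}\label{eq:local}
\int_\Omega|f|_V^2\,d\nu\leq\#\{\gamma:\gamma\Omega\cap\Omega\neq\emptyset\}\,\|f\|^2 .
\end{equation}
Hence $\|I_\phi\|$ is bounded independently of $\rho$. By unfolding,
\begin{equation}\label{eq:adjoint}
I_\phi^*v=\sum_{\gamma\in\Gamma}(\phi\circ\gamma^{-1})\,\rho(\gamma)v .
\end{equation}

\subsection{Spherical averages}

Let $A_t=\int_K\int_K\pi(ka_tk')\,dk\,dk'$ for $t\geq0$. This operator is self-adjoint and vanishes on the orthogonal complement of the $K$-invariant vectors. On $K$-invariant vectors it is a function of the foliated Laplacian $\Delta\geq0$. At the point $\frac{1-s^2}4$ of the spectrum, where $s\in[0,1]\cup i\R$, its value is the spherical function
\[
\varphi_s(t)=\int_K|a_tke_1|^{s-1}\,dk .
\]
See \cite{Kn}. Put $\Xi=\varphi_0$. Then
\begin{equation}\label{eq:sph}
\varphi_s(t)\geq e^{-(1-s)t}\ \ (0\leq s\leq1),\qquad
|\varphi_s(t)|\leq\Xi(t)\ll(1+t)e^{-t}\ \ (s\in i\R).
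\end{equation}
The space $\E(\rho,u)$ consists of the $K$-invariant vectors with spectrum in $[0,\frac{1-u^2}4]$. If $E$ is the orthogonal projection onto it, then \eqref{eq:sph} gives
\begin{align}
\langle\pi(a_t)f,f\rangle&\geq e^{-(1-u)t}\|f\|^2\qquad(f\in\E(\rho,u)),\label{eq:slow}\\
A_t&\geq e^{-(1-u)t}E-\Xi(t)\,\mathrm{Id}.\label{eq:opineq}
\end{align}
Finally, let $\mu_0$ be the $K$-invariant probability measure on $\mathbf{P}^1(\R)$, and let $J_t$ be the density of $(a_t)_*\mu_0$ with respect to $\mu_0$. Then
\begin{equation}\label{eq:Xi}
\Xi(t)=\int J_t^{1/2}\,d\mu_0 .
\end{equation}

\subsection{Recurrence and contraction}

We use the following results from the literature.

\begin{thm}[Eskin--Masur \cite{EM}, Athreya \cite{A}; see also {\cite[\S6]{AG}}]\label{thm:rec}
For each $\delta\in(0,1)$ there is $C_\delta>0$ such that the following holds. For each $t>0$ there are a constant $b_0$ and a $K$-invariant function $\alpha\geq1$ on the unit area stratum, with relatively compact sublevel sets, such that for all $X$,
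\[
\int_K\alpha(a_tkX)\,dk\leq C_\delta e^{-(1-\delta)t}\alpha(X)+b_0 .
\]
\end{thm}

Regard $\mathbb{H}$ as the space of positive definite quadratic forms on $\R^2$ up to scale, with the action $hz=z\circ h^{-1}$. Its closure $\overline{\mathbb{H}}$ is the space of nonzero positive semidefinite forms up to scale. We use the distance
\[
\dist(z,z')=\frac14\log\frac{\max(z/z')}{\min(z/z')},
\]
which is half the distance of curvature $-1$. A point $z\in\mathbb{H}$ and the translation charts of $X$ define a Riemann surface $X_z$, and $(hX)_{hz}=X_z$. Write $\|\cdot\|_{X_z}$ for its Hodge norm on $H^1(S;\R)$. Integrating Forni's variational inequality along a Teichm\"uller geodesic gives the next statement.

\begin{thm}[Forni {\cite[\S2]{F}}]\label{thm:forni}
For every $X$ and every $z\neq z'$ there is $r<\dist(z,z')$ such that
\[
e^{-r}\|c\|_{X_{z'}}\leq\|c\|_{X_z}\leq e^r\|c\|_{X_{z'}}
\]
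for all $c\in H^1(S;\R)$ that are symplectically orthogonal to $p(P_X)$.
\end{thm}

\begin{thm}[Beardon \cite{B}]\label{thm:beardon}
Suppose $F:\mathbb{H}\to\mathbb{H}$ satisfies $\dist(Fz,Fz')<\dist(z,z')$ whenever $z\neq z'$. Then the iterates $F^n(z)$ converge to a point of $\overline{\mathbb{H}}$ that does not depend on $z$.
\end{thm}

We also use the norm of \cite[\S2.2.2]{AGY} on tangent vectors $v\in H^1(S,\Sigma;\mathbf{C})$,
\[
\|v\|_X=\sup_s\frac{|v(s)|}{|x(s)+iy(s)|},
\]
where $s$ runs over the saddle connections of $X$. It is a continuous $\Gamma$-invariant Finsler metric. The surfaces $X$ and $a_{-t}X$ have the same saddle connections. For $t\geq0$ the map $a_{-t}$ multiplies a real vector by $e^{-t}$, and multiplies each denominator by at least $e^{-t}$. Therefore
\begin{equation}\label{eq:nonexp}
\text{for $t\geq0$, $a_{-t}$ does not increase the length of a path along which $y$ is constant.}
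\end{equation}

\section{Covectors and the projective line}

Let $S^*$ be the cosphere bundle of $\tN$, that is, the space of nonzero covectors up to positive scalars. The group $G\times\Gamma$ acts on it.

\begin{prop}\label{prop:boundary}
There is a Borel map $\xi\mapsto\beta_\xi$ from $S^*$ to the probability measures on $\mathbf{P}^1(\R)$ such that $\beta_{\gamma\xi}=\beta_\xi$ for $\gamma\in\Gamma$, and $\beta_{h\xi}=h_*\beta_\xi$ for $h\in G$.
\end{prop}

\begin{proof}
A nonzero quadratic form $Q$ on $\R^2$, taken up to scale, determines a probability measure on $\mathbf{P}^1(\R)$. If $Q$ is definite, take the measure invariant under $\mathrm{SO}(Q)$. Otherwise take the uniform measure on the one or two null lines of $Q$. This assignment is Borel and $G$-equivariant. So it suffices to attach such a form to each nonzero covector $\xi$ at a point $X$, in a Borel, $\Gamma$-invariant and $G$-equivariant way. We divide $S^*$ into four invariant Borel sets.

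\emph{Case 1: $\xi$ does not vanish on the tangent space of the $G$-orbit.} Then $\xi$ gives a nonzero element of $\mathfrak{sl}_2^*$. The coadjoint representation is isomorphic to the representation on quadratic forms on $\R^2$, so we obtain $Q$.

In the other cases, extend $\xi$ to the cone over $\tN$ by zero in the radial direction. The $G$-orbit and the radial direction together span $P_X\otimes\R^2$. Thus $\xi$ is a nonzero linear map
\[
\ell:\R^2\to(T_X/P_X)^* .
\]
Since $T_X$ and $P_X$ are constant along the $G$-orbit, $h\xi$ corresponds to $\ell\circ h^{-1}$. Put $R=T_X\cap\ker p$, which meets $P_X$ only in zero.

\emph{Case 2: some $\ell(v)$ does not vanish on $R$.} Fix a Euclidean norm on $\ker p$. It is $\Gamma$-invariant and induces a norm on $R^*$. Take $Q(v)=|\ell(v)|_R|^2$, the squared norm of the restriction of $\ell(v)$ to $R$.

In the remaining cases $\ell$ takes values in $W^*$, where
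\[
W=p(T_X)/p(P_X)\cong p(T_X)\cap p(P_X)^\perp .
\]

\emph{Case 3: $\ell$ has rank one.} Take the positive semidefinite form whose null line is $\ker\ell$.

\emph{Case 4: $\ell$ is injective.} For $z\in\mathbb{H}$, let $|\cdot|_z$ be the norm on $W^*$ dual to the restriction of $\|\cdot\|_{X_z}$ to $W$. Define
\[
F_\xi:\mathbb{H}\to\mathbb{H},\qquad F_\xi(z)=\big[\,v\mapsto|\ell(v)|_z^2\,\big].
\]
The inequalities of Theorem \ref{thm:forni} pass to the subspace $W$ and then to its dual. So for $z\neq z'$ the ratio $|\ell(v)|_z^2/|\ell(v)|_{z'}^2$ lies in $[e^{-2r},e^{2r}]$ for all $v\neq0$, and
\[
\dist(F_\xi z,F_\xi z')\leq r<\dist(z,z').
\]
Let $Q=\lim_nF_\xi^n(z)\in\overline{\mathbb{H}}$, which exists by Theorem \ref{thm:beardon}. It is Borel in $\xi$, being a pointwise limit of continuous functions. We have $F_{\gamma\xi}=F_\xi$, and the identity $(hX)_{hz}=X_z$ gives $F_{h\xi}=hF_\xi h^{-1}$. The limit does not depend on $z$, so $Q$ is $\Gamma$-invariant and $G$-equivariant.
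\end{proof}

\section{Uniform finiteness}

In this section we prove Theorem \ref{thm:uniform}. Consider unitary representations $(\rho_n,V_n)$ of $\Gamma$ and $K$-invariant unit vectors $f_n\in L^2(\rho_n)$. We call the sequence \emph{null} if
\[
|I_\phi f_n|_{V_n}\to0\qquad\text{for every real }\phi\in C_c^\infty(\tN).
\]

\begin{prop}\label{prop:null}
For every null sequence, every $\delta\in(0,1)$ and every $t>0$,
\[
\limsup_{n\to\infty}|\langle\pi(a_t)f_n,f_n\rangle|\leq\Xi(t)+C_\delta e^{-(1-\delta)t}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:uniform} from Proposition \ref{prop:null}]
Choose real functions $\psi_1,\psi_2,\ldots\in C_c^\infty(\tN)$ such that every real $\phi\in C_c^\infty(\tN)$ is an $L^2$ limit of functions from this list with supports in one compact set. Suppose the theorem is false. Then for each $n$ it fails for the family $\sqrt n\,\psi_1,\dots,\sqrt n\,\psi_n$. So there are $\rho_n$ and a unit vector $f_n\in\E(\rho_n,u)$ with
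\[
\sum_{j\leq n}|I_{\psi_j}f_n|^2<\frac1n .
\]
By \eqref{eq:local} this sequence is null. Take $\delta=u/2$. By \eqref{eq:slow} and Proposition \ref{prop:null},
\[
e^{-(1-u)t}\leq\Xi(t)+C_\delta e^{-(1-u/2)t}\qquad\text{for all }t>0,
\]
which is false for large $t$. This proves the inequality in the theorem. It shows that $\E(\rho,u)$ injects into $V^m$, which gives the bound on the dimension.
\end{proof}

The rest of the section proves Proposition \ref{prop:null}. Fix $t$ and $\delta$. We first pass to a subsequence along which the upper limit is a limit, so that we are free to pass to further subsequences.

\subsection{Defect measures}

Call an operator on $L^2(\tN,\nu)$ \emph{negligible} if it is compact and its Schwartz kernel has compact support. A scalar operator acts on $V_n$-valued functions by tensoring with the identity, and this does not change its norm. If $B$ is negligible, then
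\begin{equation}\label{eq:negl}
\|Bf_n\|_{L^2(\tN;V_n)}\to0 .
\end{equation}
Indeed, this is the definition of a null sequence when the kernel of $B$ is a finite sum of products of test functions. The general case follows by approximation in operator norm, using \eqref{eq:local}.

We recall some standard facts about pseudodifferential operators \cite[\S18.1]{Ho}. Each $a\in C_c^\infty(S^*)$ is the principal symbol of a bounded operator $\Op(a)$ of order zero with compactly supported kernel. Modulo negligible operators:
\begin{itemize}
\item the map $\Op$ is linear and multiplicative, and it respects adjoints;
\item it commutes with the action of diffeomorphisms preserving $\nu$;
\item if $a$ is a function on $\tN$, then $\Op(a)$ is multiplication by $a$.
\end{itemize}

\begin{lem}\label{lem:defect}
After passing to a subsequence, there is a positive Radon measure $\eta$ on $S^*$ such that
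\[
\int\langle\Op(a)f_n,f_n\rangle\,d\nu\to\int a\,d\eta\qquad\text{for all }a\in C_c^\infty(S^*).
\]
It is invariant under $\Gamma$ and $K$, and $\int w\,d\eta\leq1$. For $h\in G$, the same limit formula holds with $\pi(h)f_n$ in place of $f_n$ and $h_*\eta$ in place of $\eta$.
\end{lem}

\begin{proof}
This is the construction of \cite{Ge,T}, with \eqref{eq:negl} in place of weak convergence. Write $L_n(a)$ for the left hand side. By \eqref{eq:negl}, $L_n$ is asymptotically linear, and asymptotically real on real symbols.

Let $a\geq0$, and let $\psi\in C_c^\infty(\tN)$ be real and equal to $1$ near the projection of the support of $a$. For $\epsilon>0$ we have $a+\epsilon\psi^2=b^2$, where $b=\psi\sqrt{a+\epsilon}$ is smooth. Hence
\[
L_n(a)+\epsilon\int\psi^2|f_n|^2\,d\nu=\|\Op(b)f_n\|^2+o(1).
\]
Letting $\epsilon\to0$ shows that every limit point of $L_n(a)$ is nonnegative. For real $a$, apply this to $\psi^2\sup|a|\pm a$. Together with \eqref{eq:local} this gives $\limsup|L_n(a)|\leq C_\psi\sup|a|$. A diagonal argument and the Riesz representation theorem now produce $\eta$.

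The statement about $\pi(h)f_n$ follows from the equivariance of $\Op$. So does the invariance of $\eta$, because $f_n\circ k=f_n$ and $f_n\circ\gamma=\rho_n(\gamma)f_n$ with $\rho_n(\gamma)$ unitary. Finally, taking $a$ to be a function on $\tN$ with $0\leq a\leq w$ gives $\int w\,d\eta\leq1$.
\end{proof}

\subsection{The compact part}

\begin{lem}\label{lem:compact}
Let $\chi:\tN\to[0,1]$ be smooth, $\Gamma$-invariant and compactly supported modulo $\Gamma$. Then
\[
\limsup_{n\to\infty}\Big|\int_\N\chi^2\langle\pi(a_t)f_n,f_n\rangle\Big|\leq\Xi(t).
\]
\end{lem}

\begin{proof}
Put $\psi=\omega\chi\in C_c^\infty(\tN)$, so that $\psi^2=w\chi^2$. If $b$ is a smooth positive function on $S^*$, then multiplication by $\psi^2$ differs from $\Op(\psi b^{-1/2})^*\Op(\psi b^{1/2})$ by a negligible operator. By the Cauchy--Schwarz inequality and Lemma \ref{lem:defect}, the upper limit is at most
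\begin{equation}\label{eq:CS}
\Big(\int\psi^2b\;d(a_t)_*\eta\Big)^{1/2}\Big(\int\psi^2b^{-1}\,d\eta\Big)^{1/2}.
\end{equation}
Both integrals are over a compact subset of $S^*$. By dominated convergence, the bound therefore holds for every Borel function $b$ that is bounded above and away from zero. We take
\[
b(\xi)=\int_{\mathbf{P}^1(\R)}J_t^{-1/2}\,d\beta_\xi,
\]
with $\beta$ as in Proposition \ref{prop:boundary}. This function is $\Gamma$-invariant. By Jensen's inequality, $b(\xi)^{-1}\leq\int J_t^{1/2}\,d\beta_\xi$.

Since $\eta$ is $\Gamma$-invariant, the integral $\int wF\,d\eta$ of a $\Gamma$-invariant function $F\geq 0$ is unchanged if $w$ is replaced by $w\circ h$ with $h\in G$. It follows that the measure
\[
\bar\eta=\int w(\xi)\,\beta_\xi\,d\eta(\xi)
\]
on $\mathbf{P}^1(\R)$ is $K$-invariant. Its mass is at most $1$, so $\bar\eta\leq\mu_0$. Using $\psi^2\leq w$, the equivariance of $\beta$, and \eqref{eq:Xi}, we get
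\begin{align*}
\int\psi^2b\;d(a_t)_*\eta&\leq\int w\,(b\circ a_t)\,d\eta=\int J_t^{-1/2}\,d(a_t)_*\bar\eta\leq\int J_t^{1/2}\,d\mu_0=\Xi(t),\\
\int\psi^2b^{-1}\,d\eta&\leq\int J_t^{1/2}\,d\bar\eta\leq\Xi(t).
\end{align*}
So \eqref{eq:CS} is at most $\Xi(t)$.
\end{proof}

\subsection{The cusps}

Let $\alpha$ and $b_0$ be given by Theorem \ref{thm:rec} for our $t$ and $\delta$, and let $R>1$. Choose $\chi$ as in Lemma \ref{lem:compact}, equal to $1$ at every $X$ with $\alpha(X)\leq R$ or $\alpha(a_{-t}X)\leq R$. Put
\[
F=|f_n|_{V_n}\mathbf{1}_{\{\alpha>R\}} .
\]
This is a $K$-invariant function on $\N$ of norm at most $1$, and
\[
\Big|\int_\N(1-\chi^2)\langle\pi(a_t)f_n,f_n\rangle\Big|\leq\int_\N F(X)F(a_{-t}X).
\]
We bound the integrand by
\[
\frac12F(X)^2\,\frac{\alpha(a_{-t}X)}{\alpha(X)}+\frac12F(a_{-t}X)^2\,\frac{\alpha(X)}{\alpha(a_{-t}X)} .
\]
The functions $F$ and $\alpha$ are $K$-invariant, and $a_{-t}$ is conjugate to $a_t$ in $K$. So the integral of this expression equals
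\[
\int_\N\frac{F(X)^2}{\alpha(X)}\int_K\alpha(a_tkX)\,dk,
\]
which is at most $C_\delta e^{-(1-\delta)t}+b_0/R$. Adding the estimate of Lemma \ref{lem:compact} and letting $R\to\infty$ proves Proposition \ref{prop:null}. \qed

\section{Returns in a congruence class}

From now on $\N=\M$. Fix a compact set $\Omega\subset\tM$. For $\gamma\in\Gamma$ and $t\geq0$ put
\[
p_t(\gamma)=\nu(\Omega\cap a_{-t}\gamma\Omega).
\]
By proper discontinuity the sets $\gamma\Omega$ have bounded overlap, so
\begin{equation}\label{eq:total}
\sum_{\gamma\in\Gamma}p_t(\gamma)\ll_\Omega1 .
\end{equation}

\begin{prop}\label{prop:count}
For all $t\geq0$, $q\geq2$ and $\sigma\in\Gamma_q$,
\[
\sum_{\Pi_q(\gamma)=\sigma}p_t(\gamma)\ll_\Omega\big(e^{-t}+q^{-1}\big)^{2g}.
\]
\end{prop}

\begin{proof}
Let $\widehat\Omega$ be the compact set obtained by dilating the surfaces of $\Omega$ by factors in $[1,2]$. Both $a_t$ and $\Gamma$ preserve area. So $p_t(\gamma)$ is a fixed multiple of the Lebesgue measure of $\widehat\Omega\cap a_{-t}\gamma\widehat\Omega$ in period coordinates.

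By a \emph{box} we mean a set which, in a period chart, is a product of an open ball in $x$ and an open ball in $y$, and which is relatively compact in that chart. Cover $\widehat\Omega$ by finitely many boxes $B=B_1\times B_2$. For each one choose a relatively compact open set $U\supset\overline B$ on which the period map is injective. There is $\epsilon>0$ such that, for each of these boxes, every path of Finsler length at most $\epsilon$ starting in $B$ stays in $U$.

Now cover $\widehat\Omega$ again, by finitely many boxes $B'=B_1'\times B_2'$ so small that every straight segment in $B'$ has length at most $\epsilon$. It suffices to bound the sum of the measures of $B\cap a_{-t}\gamma B'$ for one pair $B,B'$. Choose $c\in H^1(S,\Sigma;\Z)$ and a positive integer $L$ with $c/L\in B_1'$.

Fix $y\in B_2$, and consider the slices
\[
Y_\gamma=\{x\in B_1:\ a_t(x,y)\in\gamma B'\}.
\]
Comparing periods gives $Y_\gamma\subset e^{-t}\gamma B_1'$. Since $\gamma$ acts on $H^1(S,\Sigma;\R)$ with determinant $\pm1$,
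\begin{equation}\label{eq:slice}
\mathrm{vol}(Y_\gamma)\ll e^{-dt}.
\end{equation}

We next count the $\gamma$ for which $Y_\gamma$ is nonempty. Take $X=(x,y)\in B$ with $a_tX=\gamma X'$, where $X'=(x',y')\in B'$. The segment from $X'$ to $(c/L,y')$ lies in $B'$ and has length at most $\epsilon$. Its image under $a_{-t}\gamma$ starts at $X$, and by \eqref{eq:nonexp} it also has length at most $\epsilon$. So it ends at a point $Z_\gamma\in U$ such that
\[
Z_\gamma\text{ has periods }(e^{-t}\gamma c/L,\ y),\qquad a_tZ_\gamma\in\gamma B'.
\]
This has two consequences.
\begin{enumerate}
\item The periods are bounded on $U$, so the integral vector $\gamma c$ has norm $O(e^t)$.
\item The period map is injective on $U$, so $\gamma c$ determines $Z_\gamma$. If $Y_\gamma$ and $Y_{\gamma'}$ are nonempty and $\gamma c=\gamma'c$, then $\gamma B'$ meets $\gamma'B'$. Hence each value of $\gamma c$ arises from $O(1)$ such elements $\gamma$.
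\end{enumerate}

The map $H^1(S,\Sigma;\Z)\to H^1(S;\Z)$ is onto, with kernel of rank $d-2g$. In a basis adapted to it, the condition $\Pi_q(\gamma)=\sigma$ prescribes $2g$ of the coordinates of $\gamma c$ modulo $q$. So the number of $\gamma$ with $\Pi_q(\gamma)=\sigma$ and $Y_\gamma\neq\emptyset$ is
\[
\ll(1+e^t/q)^{2g}\,e^{(d-2g)t}.
\]
Multiply by \eqref{eq:slice} and integrate over $y\in B_2$.
\end{proof}

\section{Proof of the density theorem}

We prove Theorem \ref{thm:twisted}, which contains Theorem \ref{thm:main}. Implied constants depend only on $\M$ and $u$.

Let $\phi_1,\dots,\phi_m$ be given by Theorem \ref{thm:uniform}. Let $\Omega$ be a $K$-invariant compact set containing their supports. For a finite dimensional unitary representation $(\rho,V)$ of $\Gamma_q$, define
\[
I=(I_{\phi_1},\dots,I_{\phi_m}):L^2(\rho)\to V^m,\qquad M_t=IA_tI^* .
\]
Thus $M_t$ is a self-adjoint operator on the finite dimensional space $V^m$. We bound its Hilbert--Schmidt norm from below and from above.

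\begin{lem}\label{lem:lower}
There is $t_0=t_0(\M,u)$ such that for all $t\geq t_0$,
\[
N(\rho,u)\leq4e^{2(1-u)t}\,\|M_t\|_{\mathrm{HS}}^2 .
\]
\end{lem}

\begin{proof}
Let $E$ be the projection onto $\E(\rho,u)$. Theorem \ref{thm:uniform} says that $EI^*IE\geq E$. The operators $(IE)^*(IE)$ and $(IE)(IE)^*=IEI^*$ have the same nonzero eigenvalues. So $IEI^*$ has $N(\rho,u)$ eigenvalues that are at least $1$.

By \eqref{eq:opineq},
\[
M_t\geq e^{-(1-u)t}IEI^*-\|I\|^2\,\Xi(t)\,\mathrm{Id}.
\]
The norm $\|I\|$ is bounded independently of $\rho$. By \eqref{eq:sph} we may therefore choose $t_0$ so that $\|I\|^2\Xi(t)\leq\frac12e^{-(1-u)t}$ for $t\geq t_0$. By the min-max principle, $M_t$ then has at least $N(\rho,u)$ eigenvalues that are at least $\frac12e^{-(1-u)t}$.
\end{proof}

\begin{lem}\label{lem:upper}
For all $t\geq0$,
\[
\|M_t\|_{\mathrm{HS}}^2\ll\dim\rho\cdot\big(e^{-2gt}+\theta(\rho)\big).
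\]
\end{lem}

\begin{proof}
By \eqref{eq:adjoint}, the $(i,j)$ block of $M_t$ is the finite sum $\sum_\gamma m_{ij}(\gamma)\rho(\gamma)$, where
\[
m_{ij}(\gamma)=\int_{\tM}\phi_i\cdot A_t(\phi_j\circ\gamma^{-1})\,d\nu .
\]
We have $|\phi_i|\ll\mathbf{1}_\Omega$, and $\Omega$ is $K$-invariant. Since $a_t$ and $a_{-t}$ are conjugate in $K$, this gives $|m_{ij}(\gamma)|\ll p_t(\gamma)$. Hence
\[
\|M_t\|_{\mathrm{HS}}^2\ll\sum_{\gamma,\gamma'}p_t(\gamma)\,p_t(\gamma')\,\big|\tr\rho(\gamma^{-1}\gamma')\big| .
\]
By \eqref{eq:total} and Proposition \ref{prop:count}, the pairs with $\Pi_q(\gamma')=\pm\Pi_q(\gamma)$ contribute $O(\dim\rho\cdot(e^{-t}+q^{-1})^{2g})$. By \eqref{eq:total} and the definition of $\theta$, the other pairs contribute $O(\dim\rho\cdot\theta(\rho))$. Finally $q^{-2g}\leq\theta(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Write $\theta=\theta(\rho)$. If $\theta>e^{-2gt_0}$, the theorem follows from the bound $N(\rho,u)\leq m\dim\rho$ of Theorem \ref{thm:uniform}. Otherwise define $t\geq t_0$ by $e^{-2gt}=\theta$. Lemmas \ref{lem:lower} and \ref{lem:upper} give
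\[
N(\rho,u)\ll\theta^{-(1-u)/g}\cdot\theta\,\dim\rho=\dim\rho\cdot\theta^{(g-1+u)/g}.\qedhere
\]
\end{proof}

The argument also applies to the normal covers defined by the action of $\Gamma$ on $H^1(S,\Sigma;\Z/q\Z)$, which are studied in \cite{MR}. There all $d$ coordinates of $\gamma c$ are prescribed modulo $q$ in the proof of Proposition \ref{prop:count}. Taking $t=\log q$ bounds the number of eigenvalues in $[0,\frac{1-u^2}4]$ by $O(q^{-(d-2+2u)})$ times the degree.

\section{Quadratic differentials}

Proposition \ref{prop:count} uses the fact that the level structure lives on the same lattice as the periods. This is not so for quadratic differentials, and we now prove Proposition \ref{prop:quad}. In this section $\mathbb{H}$ and the $G$-orbits modulo $K$ carry the metric of curvature $-1$.

\begin{proof}[Proof of Proposition \ref{prop:quad}]
Let $\widehat\Q\to\Q$ be the cover with deck group $\SL_2(\Z)$ obtained by marking the homology of the closed torus. Let $\tau:\widehat\Q\to\mathbb{H}$ be the modulus of that torus. It is $K$-invariant, $\SL_2(\Z)$-equivariant, and holomorphic along each Teichm\"uller disc.

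Suppose $X$ is the differential $\phi(z)\,dz^2$ on a flat torus. The Teichm\"uller disc of $X$ is tangent to the Beltrami differential $\bar\phi/|\phi|$. By Rauch's formula, the norm $D(X)$ of the derivative of $\tau$ along the disc is the absolute value of the mean of $\bar\phi/|\phi|$ over the torus. Almost every $\phi$ is nonconstant, so $D<1$ almost everywhere. Normalizing the measure of $\Q$ to have mass one, we have
\[
\ell:=\int_\Q D^2<1 .
\]
The spectrum of $\mathbb{H}$ begins at $\frac14$. So we can choose a nonzero real $\psi\in C_c^\infty(\mathbb{H})$ such that
\[
\lambda:=\ell\cdot\frac{\int_{\mathbb{H}}|\nabla\psi|^2}{\int_{\mathbb{H}}\psi^2}<\frac14 .
\]

For $h\in G$ put $f_h(X)=\psi(h\tau(X))$. Its gradient along the Teichm\"uller disc has norm $D(X)\,|\nabla\psi|(h\tau(X))$. Integrating over $h\in G/\SL_2(\Z)$ and unfolding, we obtain for a constant $c_0>0$
\[
\int_{G/\SL_2(\Z)}\int_{\widehat\Q}|\nabla f_h|^2=c_0\,\ell\int_{\mathbb{H}}|\nabla\psi|^2,\qquad
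\int_{G/\SL_2(\Z)}\int_{\widehat\Q}f_h^2=c_0\int_{\mathbb{H}}\psi^2 .
\]
Hence there is $h$ for which $f=f_h$ is a nonzero element of $L^2(\widehat\Q)$ with $\|\nabla f\|^2\leq\lambda\|f\|^2$.

The support of $f$ lies over a compact subset of $\mathbb{H}$. So the set $\mathcal{F}$ of $\gamma\in\SL_2(\Z)$ for which this support meets its $\gamma$-translate is finite. For large $q$ we have $\mathcal{F}\cap\Lambda(q)=\{1\}$, and then $f$ descends to a function on $\Q(q)$ with the same Rayleigh quotient. Each translate of it under the deck group $\SL_2(\Z/q\Z)$ has support meeting those of at most $|\mathcal{F}|$ translates. We can thus select at least $|\SL_2(\Z/q\Z)|/|\mathcal{F}|$ translates with disjoint supports.

The Rayleigh quotient is at most $\lambda$ on the span of these translates. So the spectral subspace for $[0,\lambda]$ has at least this dimension. By \cite{AG} it is spanned by eigenfunctions. The eigenvalue $0$ is simple, because $\Q(q)$ is connected and hence ergodic \cite{Ma,V}. The proposition follows.
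\end{proof}

\end{document}
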